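\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\bH}{\mathbf H}
\newcommand{\uH}{\underline{\mathbf H}}
\newcommand{\bI}{\mathbf I}
\newcommand{\bp}{\mathbf p}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\cost}{cost}

\begin{document}

\title[Furstenberg set problem in Grassmannians]{Furstenberg set problem for $k$-geodesics in Grassmannians}
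\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a set of $l$-planes in $\R^n$, and suppose that each member of a $t$-dimensional family of $m$-planes contains an $s$-dimensional subset of $E$. We determine the least possible Hausdorff dimension of $E$ for all $0\le l<m<n$ and all $s,t>0$. Gan's Kakeya estimate for Grassmannians is the case where $E$ contains every $l$-plane of each $m$-plane. The proof combines the planar theorem of Ren and Wang with a resampling argument and a matrix version of Mann's theorem on sumsets.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about unions of fractal subsets of totally geodesic submanifolds in Grassmannians. We first recall what is known for unions of entire submanifolds.

Let $A(l,n)$ be the set of affine $l$-planes in $\R^n$. For $V\in A(m,n)$, the $l$-planes contained in $V$ form a totally geodesic submanifold $A(l,V)\subset A(l,n)$ of dimension $k=(l+1)(m-l)$. Gan \cite{G2} called it a $k$-geodesic and proved the following sharp estimate. (We always write $\dim$ for Hausdorff dimension.)

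\begin{theorem}[Gan]\label{gan}
Let $0\le l\le m\le d<n$ be integers and $\beta\in[0,m+1]$. If $\cV\subset A(m,n)$ is a Borel set of dimension $(m+1)(d-m)+\beta$, then
\[\dim\Big(\bigcup_{V\in\cV}A(l,V)\Big)\ge (l+1)(d-l)+\min\{l+1,\beta\}.\]
\end{theorem}

\begin{remark}
The case $l=0$ was conjectured by H\'era \cite{He}. It was proved by Zahl \cite{Za} for lines and by Gan \cite{G1} in general. The case $l=m$ is a tautology.
\end{remark}

If we keep only an $s$-dimensional part of each submanifold, the Kakeya problem becomes the Furstenberg set problem. For points and lines in the plane, this was solved by Ren and Wang \cite{RW}, building on work of Orponen and Shmerkin \cite{OS1,OS2}.

\begin{theorem}[Ren--Wang]\label{rw}
Let $s\in(0,1]$ and $t\in(0,2]$. If $E\subset\R^2$ meets each line of a $t$-dimensional family in dimension at least $s$, then $\dim E\ge s+\min\{t,\frac{s+t}2,1\}$.
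\end{theorem}

\subsection{Furstenberg set problem for \texorpdfstring{$k$}{k}-geodesics}

Fix integers $0\le l<m<n$. Throughout the paper,
\[a=l+1,\qquad b=m-l,\qquad c=n-m.\]
Thus $\dim A(l,V)=ab$ and $\dim A(m,n)=(a+b)c$.

\begin{definition}
Let $0<s\le ab$ and $0<t\le(a+b)c$. A set $E\subset A(l,n)$ is an \emph{$(s,t;m)$-Furstenberg set} if there is $\cV\subset A(m,n)$ with $\dim\cV\ge t$ such that $\dim(E\cap A(l,V))\ge s$ for every $V\in\cV$. No measurability is assumed.
\end{definition}

\begin{question}\label{Q}
What is the least dimension of an $(s,t;m)$-Furstenberg set in $A(l,n)$?
\end{question}

The answer is expressed through a finite problem about matrices. A \emph{$(p,q)$-pair} consists of a matrix $\lambda\in\{0,1\}^{a\times b}$ with $p$ ones and a matrix $\nu\in\{0,1\}^{b\times c}$ with $q$ ones. Let $\varphi(p,q)$ be the least number of nonzero entries of the product $\lambda\nu$ over all $(p,q)$-pairs. Let $\chi(p,q)=1$ if, for some minimizing pair, an entry of $\lambda\nu$ is equal to $1$. Otherwise let $\chi(p,q)=0$. For $s\in[0,ab]$ and $\mu\in[0,bc]$, define
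\begin{equation}\label{Phi}
\Phi(s,\mu)=\varphi(p,q)-\chi(p,q)\,(p+q-1-s-\mu)_+,\qquad p=\lceil s\rceil,\ q=\lceil\mu\rceil .
\end{equation}
Finally, define
\begin{equation}\label{F}
F(s,t)=s+\min_{0\le\mu\le bc}\max\{\Phi(s,\mu),\,t-\mu\}.
\end{equation}
One should think of $\mu$ as the dimension of the set of planes in $\cV$ that contain a typical element of $E$.

\begin{theorem}[Main theorem]\label{main}
Let $0\le l<m<n$, $0<s\le ab$ and $0<t\le(a+b)c$. Every $(s,t;m)$-Furstenberg set $E\subset A(l,n)$ satisfies
\[\dim E\ge F(s,t).\]
For every choice of the parameters, equality holds for some compact $E$.
\end{theorem}

Here are two cases where $F$ has a short closed form. They are computed in the Appendix.

\begin{corollary}\label{cor1}
Let $t=(m+1)(d-m)+\beta>0$, where $m\le d<n$ is an integer and $\beta\in[0,m+1]$. Let $s=(l+1)(m-l)-\theta$ with $0\le\theta<1$. The least dimension of an $(s,t;m)$-Furstenberg set in $A(l,n)$ is
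\[(l+1)(d-l)-\theta+\min\Big\{l+1,\ \frac{l+1+\beta-\theta}{2},\ \beta\Big\}.\]
\end{corollary}

At $\theta=0$ the middle term is redundant. So Theorem \ref{gan} remains true when each $A(l,V)$ is replaced by an arbitrary subset of full dimension. For $\theta>0$, the middle term is the smallest one when $|\beta-(l+1)|<\theta$.

\begin{corollary}\label{cor2}
Let $m=l+1$ and $p=\lceil s\rceil$. If $t=(p+1)e+\beta$, where $0\le e<n-m$ is an integer and $\beta\in[0,p+1]$, then the least dimension of an $(s,t;m)$-Furstenberg set in $A(l,n)$ is
\[s+pe+\min\Big\{p,\ \frac{s+\beta}2,\ \beta\Big\}.\]
If $t\ge(p+1)(n-m)$, it is $s+t-(n-m)$.
\end{corollary}

\begin{remark}
Earlier work on Question \ref{Q} concerns the boundary cases $l=0$ and $m=n-1$. For $l=0$, there are general lower bounds by H\'era, Keleti and M\'ath\'e \cite{HKM} and H\'era \cite{He}. Over prime fields, Gan \cite{G3} reduced the case $l=0$ to the plane. For points and hyperplanes in $\R^n$, the sharp bound is due to Cs\"ornyei and Stull when $s>n-2$ (see \cite[Section 1]{Nie}) and to Nie \cite{Nie} for all $s$. Theorem \ref{main} agrees with their bound. The case $m=n-1$ is equivalent by duality to a problem about bundles of planes through points. Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} obtained optimal estimates for it under an additional spread-out hypothesis, which we do not make. Our main interest is the general case $l\ge1$, $m\le n-2$, where we know of no earlier sharp result besides Theorem \ref{gan}.
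\end{remark}

\subsection{Key ideas in the proof}

In local coordinates $L=(A,Y)$ and $V=(B,X)$, the relation $L\subset V$ reads $Y=X+AB$. Here $A$ is an $a\times b$ matrix and $B$ is a $b\times c$ matrix. In the boundary cases above, one of $A,B$ is a vector. In general both are matrices, many pairs $(\lambda,\nu)$ compete to be extremal, and a fractal set may follow different pairs at different scales. This is the main difficulty.

We take a random incident pair $(L,V)$ and estimate its mutual information. For each entry of $A$ and $B$, we record the set of logarithmic scales at which it carries entropy. Multiplying entries corresponds to adding these sets of scales. We show that the mutual information is at least the total size of the resulting matrix of sumsets. To do so, we remove one block of digits of the relation $Y=X+AB$ at a time, by making $L$ and $V$ conditionally independent. Each removal lowers the mutual information by an amount given by the planar theorem, and it does not lower the recorded entropies. The matrix of sumsets is then estimated by a matrix version of Mann's theorem.

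Recording entropy scale by scale follows the use of branching functions in \cite{OS1,OS2,RW}. Conditionally independent resampling is a familiar device in information theory \cite{ZY}. The scalar sumset theorem is due to Mann \cite{Mann} and, on the real line, to Macbeath \cite{Mac}. One step in our proof of the matrix version adapts Dyson's transform \cite{Dy}. The choice of a starting scale in Section \ref{sec6} plays the role of the broad-narrow argument in \cite{Za,G1,G2}.

\subsection{Structure of the paper}

Section \ref{sec2} contains the sharp examples. Section \ref{sec3} sets up the entropy notation and the planar input. The matrix version of Mann's theorem is proved in Section \ref{sec4}, and the mutual information estimate in Section \ref{sec5}. We deduce Theorem \ref{main} in Section \ref{sec6}.

\section{Sharp examples}\label{sec2}

We start with a property of $\Phi$, which shows that the minimum in \eqref{F} is attained.

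\begin{lemma}\label{lsc}
$\Phi$ is nondecreasing in each variable, and $\Phi(s',\mu')\to\Phi(s,\mu)$ as $s'\uparrow s$, $\mu'\uparrow\mu$. Consequently, $\Phi$ and $F$ are lower semicontinuous.
\end{lemma}

\begin{proof}
Let $p,q\ge1$. Deleting a suitable $1$ from a minimizing pair shows that $\varphi(p-1,q)$ and $\varphi(p,q-1)$ are at most $\varphi(p,q)-\chi(p,q)$. On $(p-1,p]\times(q-1,q]$, the function $\Phi$ is continuous and nondecreasing, with values between $\varphi(p,q)-\chi(p,q)$ and $\varphi(p,q)$. Also $\Phi=0$ if $s\mu=0$. This gives the claims about $\Phi$. The claim about $F$ follows since $[0,bc]$ is compact.
\end{proof}

Next we introduce coordinates. Identify $\R^n$ with $\{x_1=1\}\subset\R^{n+1}$, and each affine plane with its linear span. Write $\R^{n+1}=\R^a\times\R^b\times\R^c$, using row vectors. For $A\in\R^{a\times b}$, $B\in\R^{b\times c}$ and $X,Y\in\R^{a\times c}$, let
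\[L(A,Y)=\{(\xi,\xi A,\xi Y):\xi\in\R^a\},\]
\[V(B,X)=\{(\xi,\xi',\xi X+\xi'B):\xi\in\R^a,\ \xi'\in\R^b\}.\]
These are smooth charts of $A(l,n)$ and $A(m,n)$, and
\begin{equation}\label{inc}
L(A,Y)\subset V(B,X)\iff Y=X+AB.
\end{equation}
From now on, the indices $i,k,j$ range over $1\le i\le a$, $1\le k\le b$, $1\le j\le c$. For $u,v\in[0,1]$, put
\[u\oplus v=\begin{cases}\min\{1,u+v\}&\text{if }uv>0,\\0&\text{if }uv=0.\end{cases}\]

Let $\mu$ attain the minimum in \eqref{F}, and let $J=F(s,t)-s$. Then $J\ge\Phi(s,\mu)$ and $J+\mu\ge t$. Testing \eqref{F} at $bc$ gives $J\le ac$.

Take a minimizing $(\lceil s\rceil,\lceil\mu\rceil)$-pair $(\lambda,\nu)$. Lower at most one entry in each matrix, so that the entries sum to $s$ and $\mu$ respectively. If $\chi=1$, we use a pair for which $\lambda\nu$ has an entry equal to $1$, and we lower the two entries that produce it. The resulting matrices $(u_{ik})$, $(v_{kj})$ satisfy $\sum_{i,j}\max_k u_{ik}\oplus v_{kj}\le\Phi(s,\mu)$. So we can choose $w_{ij}$ with
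\[\max_k u_{ik}\oplus v_{kj}\le w_{ij}\le1,\qquad\sum_{i,j}w_{ij}=J.\]

Let $N$ run through a sufficiently rapidly increasing sequence of large integers. Put $D_0=\{0\}$, and for $0<\gamma\le1$ put
\[D_\gamma=\{x\in[0,1]:\operatorname{dist}(x,2^{-\lfloor\gamma N\rfloor}\Z)\le2^{-N}\text{ for all }N\}.\]
It is classical that $\dim D_\gamma=\gamma$ for the finitely many $\gamma$ that we use; see \cite[Examples 4.6 and 4.7]{Fa}. Define
\begin{align*}
\cV&=\{V(B,X):B_{kj}\in D_{v_{kj}},\ X_{ij}\in D_{w_{ij}}\},\\
E&=\{L(A,X+AB):A_{ik}\in D_{u_{ik}},\ V(B,X)\in\cV\}.
\end{align*}
The set $E$ is compact. By the product inequality, $\dim\cV\ge\mu+J\ge t$, and $\dim(E\cap A(l,V))\ge s$ for all $V\in\cV$.

Suppose $w_{ij}<1$. For each $k$, either $A_{ik}B_{kj}=0$ or $u_{ik}+v_{kj}\le w_{ij}$. Hence $(X+AB)_{ij}$ is within $O(2^{-N})$ of $2^{-\lfloor w_{ij}N\rfloor}\Z$. This is trivially true if $w_{ij}=1$. So $E$ is covered by $O(2^{(s+J)N})$ balls of radius $2^{-N}$, and $\dim E\le s+J=F(s,t)$.

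\section{Preliminary}\label{sec3}

\subsection{Entropy}

We let $\de\to0$ along a sequence of powers of $2$. Sets and random variables depend on $\de$, while exponents and implicit constants do not. All random variables take finitely many values. $H$ and $I$ denote Shannon entropy and mutual information.

For $r\in[0,1]$, let $[x]_r$ be $x$ rounded down to a multiple of $2^{-\lfloor r\log_2(1/\de)\rfloor}\sim\de^r$. We apply this entrywise to vectors and matrices. Note that $[x]_r$ is a function of $[x]_{r'}$ when $r\le r'$. A \emph{truncation} on $\R^D$ is a finite tuple of maps of the form $x\mapsto[x_e]_r$.

\begin{definition}
Let $\Omega$ be a nonempty subset of $\de\Z^D$ lying in a fixed bounded set. We say $\Omega$ is \emph{uniform} if for every truncation $f$ there is a number $\bH(f)$ such that all nonempty fibers of $f|_\Omega$ have cardinality $\de^{\bH(f)+o(1)}\#\Omega$, uniformly over the fibers.
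\end{definition}

We equip a uniform set with normalized counting measure. Then $\bH(f)=\lim H(f)/\log(1/\de)$. So $\bH$, and the corresponding limit $\bI$ of mutual information, satisfy the usual identities and inequalities. Raising one exponent in $f$ by $r$ raises $\bH(f)$ by at most $r$.

\begin{lemma}\label{unif}
After passing to a subsequence, every bounded nonempty $\Omega\subset\de\Z^D$ contains a uniform subset of cardinality $\de^{o(1)}\#\Omega$.
\end{lemma}

\begin{proof}
Enumerate the truncations with rational exponents as $f_1,f_2,\dots$. Let $\Lambda=(C\log(1/\de))^K$, where $K\to\infty$ so slowly that $K\Lambda=\de^{-o(1)}$. By pigeonholing, there are numbers $n_e$ and a subset of at least $\#\Omega/\Lambda$ points whose $f_e$-fibers in $\Omega$ have size in $[n_e,2n_e)$ for all $e\le K$. From this subset, repeatedly delete any $f_e$-fiber whose current size is less than $n_e/(2K\Lambda)$. There are at most $\#\Omega/n_e$ fibers for each $e$, so at least $\#\Omega/(2\Lambda)$ points survive. Their $f_e$-fibers have size $\de^{o(1)}n_e$. A diagonal argument gives the limits $\bH(f_e)$. Any other truncation is squeezed between rational ones with arbitrarily close values of $\bH$.
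\end{proof}

We will also meet measures that are not uniform, and for these we use the lower entropy of information-spectrum theory \cite{Han}. For random variables $\xi,\zeta$, let $\bp(\xi\mid\zeta)$ be the conditional probability of the observed value of $\xi$ given the observed value of $\zeta$. Define
\[\uH(\xi\mid\zeta)=\sup\big\{\gamma:\ \mathbb P\big(\bp(\xi\mid\zeta)\le\de^\gamma\big)\to1\big\}.\]
For truncations on a uniform set, $\uH=\bH$. We write $\xi\preceq\zeta$ if each value of $\zeta$ occurs together with only $O(1)$ values of $\xi$.

\begin{lemma}\label{mono}
If $\zeta'\preceq\zeta$ and $\xi\preceq(\xi',\zeta)$, then $\uH(\xi'\mid\zeta')\ge\uH(\xi\mid\zeta)$.
\end{lemma}

\begin{proof}
We have
\[\mathbb E\,\frac{\bp(\xi'\mid\zeta')}{\bp(\xi\mid\zeta)}\le\sum\mathbb P(\zeta=z)\,\mathbb P(\xi'=x'\mid\zeta'=z'),\]
where the sum is over the values $(x,x',z',z)$ of $(\xi,\xi',\zeta',\zeta)$ with positive probability. Summing in this order gives $O(1)$. Now use Markov's inequality.
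\end{proof}

\subsection{The planar estimate}

A finite set $P\subset\de\Z^2$ is a $(\de,t,C)$-set if every ball of radius $\rho\in[\de,1]$ contains at most $C\rho^t\#P$ of its points. We use the following discretized form of Theorem \ref{rw}.

\begin{theorem}[{\cite[Theorem 4.1]{RW}}]\label{rwd}
Given $u\in(0,1]$, $t\in(0,2]$ and $\e>0$, there is $\eta>0$ such that the following holds for small $\de$. Let $P\subset\de\Z^2\cap[0,1)^2$ be a $(\de,t,\de^{-\eta})$-set. For each $(B,X)\in P$, let $\mathbb T(B,X)\subset\de\Z^2\cap[0,1)^2$ be a $(\de,u,\de^{-\eta})$-set of at least $M$ points $(A,Y)$ with $Y=X+AB+O(\de)$. Then
\[\#\bigcup_{(B,X)\in P}\mathbb T(B,X)\ge\de^{-\min\{t,\frac{u+t}2,1\}+\e}M.\]
\end{theorem}

To match the wording of \cite{RW}, view $(A,Y)$ as the dyadic tube with slope $-A$ and intercept $Y$. Then shift intercepts by $O(\de)$ and pigeonhole $\#\mathbb T(B,X)$. We need a version whose hypotheses are symmetric in points and lines.

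\begin{lemma}\label{planar}
Given $u,v\in(0,1]$ and $\e>0$, there are $\eta,\de_0>0$ such that the following holds for dyadic $\de<\de_0$. Let $L=(A,Y)$ and $V=(B,X)$ be random points of $\de\Z^2\cap[0,1)^2$ with $|Y-X-AB|\le10\de$. Suppose that with probability at least $1-\e$,
\begin{equation}\label{plhyp}
\bp([A]_r\mid V)\le\de^{ur-\eta},\quad\bp([B]_r\mid L)\le\de^{vr-\eta}\quad\text{for all }r\in[0,1].
\end{equation}
Then $I(L;V)\ge(u\oplus v-3\e)\log(1/\de)$.
\end{lemma}

\begin{proof}
Put $w=u\oplus v$, and suppose there are counterexamples with $\eta,\de\to0$. The random variable $\iota=\log\frac{\bp(L,V)}{\bp(L)\bp(V)}$ has mean $I(L;V)$. Its negative part has mean at most $\mathbb E\exp(-\iota)\le1$. By Markov's inequality, $\iota\le(w-\e)\log(1/\de)$ with probability at least $2\e-o(1)$. So this bound and \eqref{plhyp} hold together with probability at least $\e/2$.

By dyadic pigeonholing and Lemma \ref{unif}, this event contains a uniform set $\Omega$ whose points each have original probability $\de^{o(1)}/\#\Omega$. For a truncation $f$, consider the ratio of the original probability of a fiber to its normalized counting measure in $\Omega$. This ratio is at least $\de^{o(1)}$ on $\Omega$, and its average over $\Omega$ is at most $1$. So it equals $\de^{o(1)}$ on a proportion $1-o(1)$ of $\Omega$. It follows that on $\Omega$,
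\[\bH([A]_r\mid V)\ge ur,\qquad\bH([B]_r\mid L)\ge vr,\qquad\bI(L;V)\le w-\e.\]

Let $\gamma=\inf_{0<r\le1}\bI([L]_r;[V]_r)/r$, so that $0\le\gamma<w$. We have
\[\bH([V]_r)=\bI([L]_r;[V]_r)+\bH([V]_r\mid[L]_r)\ge(\gamma+v)r.\]
Fix $R\in(0,1]$. By uniformity, the values of $[V]_R$ form a $(\de^R,\gamma+v,\de^{-o(1)})$-set. The values of $[L]_R$ occurring with a given one form a $(\de^R,u,\de^{-o(1)})$-set of size $\de^{-\bH([L]_R\mid[V]_R)+o(1)}$. Theorem \ref{rwd} gives
\[\bI([L]_R;[V]_R)\ge R\min\Big\{\gamma+v,\frac{u+v+\gamma}2,1\Big\}.\]
Thus $\gamma\ge\min\{\gamma+v,\frac{u+v+\gamma}2,1\}$. Since $v>0$, this forces $\gamma\ge w$, a contradiction.
\end{proof}

\section{A matrix version of Mann's theorem}\label{sec4}

In this section, all sets $S_{ik},T_{kj}\subset[0,1]$ are finite, possibly empty, unions of closed intervals of positive length. Isolated points created by an operation on these sets are discarded. For $\cS=(S_{ik})$ and $\cT=(T_{kj})$, put
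\[\cS(r)=\sum_{i,k}|S_{ik}\cap[0,r]|,\qquad\cT(r)=\sum_{k,j}|T_{kj}\cap[0,r]|,\]
\[Z_{ij}=[0,1]\cap\bigcup_k(S_{ik}+T_{kj}),\qquad\cost(\cS,\cT)=\sum_{i,j}|Z_{ij}|.\]

\begin{theorem}\label{mann}
Let $s,\mu>0$. If $\cS(r)\ge sr$ and $\cT(r)\ge\mu r$ for all $r\in[0,1]$, then $\cost(\cS,\cT)\ge\Phi(s,\mu)$.
\end{theorem}

When $a=b=c=1$, this is the bound $\min\{1,s+\mu\}$ of \cite{Mann,Mac}.

\begin{proof}
Call a connected component of one of the sets \emph{late} if it does not contain $0$. Suppose the theorem fails. Among all counterexamples, for all $s,\mu$, take one with the least total number $N$ of late components. Let $C<\Phi(s,\mu)$ be its cost.

Write $s=p-1+\sigma_0$ and $\mu=q-1+\tau_0$, with integers $p,q\geq 1$ and $\sigma_0,\tau_0\in(0,1]$. Abbreviate $\varphi=\varphi(p,q)$ and $\chi=\chi(p,q)$. Then
\[\Phi(s,\mu)=\varphi-\chi+\chi\gamma,\qquad\gamma=\min\{1,\sigma_0+\tau_0\}.\]
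By decreasing $\sigma_0,\tau_0$ and keeping them positive, we may assume $\sigma_0+\tau_0=\gamma$. Fix $0<\eta\le\min\{\sigma_0,\tau_0\}$ with $C<\Phi(s,\mu)-\eta$.

Let $\cK$ be the set of quadruples $(\cS,\cT,\sigma,\tau)$ with at most $N$ late components and cost at most $C$, such that $\sigma,\tau\in[\eta,1-\eta]$, $\sigma+\tau\ge\gamma$, and
\begin{equation}\label{dens}
\cS(r)\ge(p-1+\sigma)r,\qquad\cT(r)\ge(q-1+\tau)r\qquad(0\le r\le1).
\end{equation}
This set is nonempty. Any sequence in $\cK$ has a subsequence along which $\sigma,\tau$ and all endpoints converge. The limit is in $\cK$, because discarding degenerate intervals can only lower the cost. So the extrema used below are attained.

\medskip
\noindent\emph{Step 1: For every element of $\cK$, both inequalities in \eqref{dens} are strict for $0<r<1$.}

Suppose, say, that equality holds for $\cT$ at $r$. The function $\cT(x)-(q-1+\tau)x$ is nonnegative and piecewise linear. Its slopes are nonzero, since $\tau\notin\Z$. So its slope increases at $r$, which means that a late component starts at $r$. Consider the two configurations
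\[\big(S_{ik}\cap[0,r],\ T_{kj}\cap[0,r]\big),\qquad\big(S_{ik}\cap[0,1-r],\ (T_{kj}-r)\cap[0,1-r]\big).\]
After rescaling to $[0,1]$, each satisfies \eqref{dens} and has fewer than $N$ late components. So each has cost at least $\Phi(p-1+\sigma,q-1+\tau)\ge\Phi(s,\mu)$. Their sumsets account for parts of $Z_{ij}\cap[0,r]$ and $Z_{ij}\cap[r,1]$ respectively. Hence $C\ge r\Phi(s,\mu)+(1-r)\Phi(s,\mu)$, a contradiction.

\medskip
\noindent\emph{Step 2: Some element of $\cK$ has $\max\{\sigma,\tau\}\ge\gamma-\eta$.}

Choose an element that maximizes $\sigma+\tau$, and subject to this maximizes $\sigma$. It suffices to show that $\sigma$ or $\tau$ is an endpoint of $[\eta,1-\eta]$. Suppose neither is. The function $\cS(r)/r$ is continuous on $(0,1]$ and constant near $0$. By Step 1, we must have $\cS(1)=p-1+\sigma$, as otherwise $\sigma$ could be increased. Likewise $\cT(1)=q-1+\tau$.

Let $n_S,n_T$ be the numbers of components in $\cS,\cT$ whose right endpoint is less than $1$. We have $n_S\ge1$, since $\cS$ has slope at least $p$ near $0$ while $\cS(1)<p$. Move all these right endpoints by $\theta$ in $\cS$ and by $-\theta$ in $\cT$, where $|\theta|$ is small. The sum of a component from $\cS$ and a component from $\cT$ does not change within $[0,1]$. So the cost does not change.

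For the new sets, the function $\cS(r)-r\cS(1)$ vanishes at $0$ and $1$, and it is affine on fixed closed neighborhoods of these points. By Step 1, it is positive on the closure of the remaining interval when $|\theta|$ is small. So it is nonnegative, and the same holds for $\cT$. Thus \eqref{dens} holds with $(\sigma+n_S\theta,\tau-n_T\theta)$. Take $\theta>0$ if $n_S\ge n_T$, and $\theta<0$ otherwise. This contradicts maximality.

\medskip
\noindent\emph{Step 3: Compression.}

Fix $(\sigma,\tau)$ from Step 2. Among the elements of $\cK$ with these parameters, choose one that minimizes the weight
\[\sum_{i,k}(i+k)|S_{ik}|+\sum_{k,j}(j-k)|T_{kj}|.\]
For an ordered pair of sets $(G,G')$, write $G^+=G\cup[1,\infty)$. For $e\ge0$, the $e$-transform of the pair is
\[\Big(G\cup\big((G'+e)\cap[0,1]\big),\ \ G'\cap(G^+-e)\Big).\]
Up to finitely many points, it removes $W=\{x\in G':x+e\notin G^+\}$ from $G'$ and adds $W+e$ to $G$. So it preserves $|G|+|G'|$. Since $W$ is relatively open in $G'$, it has positive measure if it is nonempty. A \emph{move} applies the $e$-transform simultaneously to all pairs in one of the following lists:
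\begin{itemize}
\item[(a)] $(S_{ik},S_{i'k})$ for all $k$, where $i<i'$ are fixed;
\item[(b)] $(T_{kj},T_{kj'})$ for all $k$, where $j<j'$ are fixed;
\item[(c)] $(S_{ik},S_{ik'})$ for all $i$ and $(T_{k'j},T_{kj})$ for all $j$, where $k<k'$ are fixed.
\end{itemize}

No move increases the cost. In (a), the new pair $(Z_{ij},Z_{i'j})$ is contained in the $e$-transform of the old one, and (b) is symmetric. In (c), consider a sum $(x+e)+y$, with $x$ in the old $S_{ik'}$ and $y$ in the new $T_{kj}$. It equals $x+(y+e)$, where $y+e$ is in the old $T_{k'j}^+$. So it lies in the old $Z_{ij}$ or in $[1,\infty)$. The new sums with index $k'$ are treated in the same way. Also, a move strictly lowers the weight if some $W$ is nonempty.

We claim that every pair $(G,G')$ in every list satisfies
\begin{equation}\label{stable}
x\in G'\ \Longrightarrow\ [x,1]\subset G.
\end{equation}
Equivalently, $W$ is empty for all $e\ge0$. Fix a list. The move with $e=0$ replaces two sets by their union and intersection. It preserves $\cS(r)$ and $\cT(r)$, and it does not increase the number of late components. By minimality, all $W$ are empty for $e=0$.

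Suppose some $W$ is nonempty for some $e$, and let $e_0$ be the infimum of such $e$. The condition $G'+e\subset G^+$ is closed in $e$, so it holds at $e_0$ for all pairs in the list. Choose $e>e_0$ very close to $e_0$ with some $W$ nonempty. Each component of $G'+e_0$ lies in a component of $G^+$. Therefore the move only shortens some components of $G'$ at the right end, and extends some components of $G$ past a right endpoint less than $1$. All these changes have length at most $e-e_0$, and no late component is created. Mass is moved to the right, from points bounded away from $0$ to points bounded away from $1$. So $\cS(r)$ and $\cT(r)$ change by $O(e-e_0)$, and only on a fixed compact subset of $(0,1)$. By Step 1, the result is still in $\cK$. This contradicts minimality and proves \eqref{stable}.

\medskip
\noindent\emph{Step 4: The cost of the compressed configuration.}

We identify sets of positions with $0$-$1$ matrices. Let
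\[\lambda(x)=\{(i,k):x\in S_{ik}\},\qquad\bar\lambda(x)=\bigcup_{x'\le x}\lambda(x'),\]
and define $\nu(y),\bar\nu(y)$ from $\cT$ in the same way. By \eqref{dens}, $\#\lambda(0)\ge p$ and $\#\nu(0)\ge q$. Let $z(h)=\#\{(i,j):h\in Z_{ij}\}$, so that the cost is $\int_0^1z$.

Given $x+y=h\le1$, call $(i,j)$ \emph{missing} if $(\bar\lambda(x)\bar\nu(y))_{ij}\ne0$ but $h\notin Z_{ij}$. Suppose $(i,j)$ is missing, $(i,k)\in\bar\lambda(x)$ and $(k,j)\in\bar\nu(y)$. Then $[x,1]\not\subset S_{ik}$ and $[y,1]\not\subset T_{kj}$, since either inclusion would give $h\in S_{ik}+T_{kj}$. By \eqref{stable}, $(i,k)$ is the last element of $\bar\lambda(x)$ in its row and in its column, and $(k,j)$ is the last element of $\bar\nu(y)$ in its row. So $k$ and $(i,j)$ determine each other. We conclude that each missing entry of $\bar\lambda(x)\bar\nu(y)$ is equal to $1$. It comes from a single \emph{couple} $(i,k),(k,j)$, and different missing entries have disjoint couples.

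Call $h\in(0,1]$ \emph{bad} if $z(h)<\varphi$. Since $C<\varphi$, bad points exist. Let $h$ be bad. By \eqref{dens}, the average of $\#\lambda(x)+\#\nu(h-x)$ over $[0,h]$ exceeds $p+q-2$. So we can choose $x+y=h$ with $\#\lambda(x)+\#\nu(y)\ge p+q-1$. Let $g$ be the number of missing entries, and let
\[g_1=\#\bar\lambda(x)-p\ge0,\qquad g_2=\#\bar\nu(y)-q\ge0.\]
No couple has both $(i,k)\in\lambda(x)$ and $(k,j)\in\nu(y)$. Hence $g\le g_1+g_2+1$.

If $g\le g_1+g_2$, we can delete one member of each couple and keep at least $p$ and $q$ ones in the two matrices. Their product then has at most $z(h)<\varphi$ nonzero entries, which is impossible. So $g=g_1+g_2+1$. Deleting one member from all couples but one, we get a $(p,q)$-pair whose product has at most $z(h)+1$ nonzero entries, one of them equal to $1$. Therefore
\begin{equation}\label{bad}
\chi=1,\qquad z(h)=\varphi-1\text{ for every bad }h.
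\end{equation}

Let $h$ be bad again, and now take $x=h$, $y=0$. Let $D\subset\bar\lambda(h)$ consist of the first members of the couples. The product $(\bar\lambda(h)\setminus D)\,\nu(0)$ has at most $z(h)<\varphi$ nonzero entries, so $\#(\bar\lambda(h)\setminus D)\le p-1$. We claim that
\begin{equation}\label{ptw}
z(h')\ge\varphi-p+\#\lambda(h')\qquad(0<h'\le h).
\end{equation}
If $\#\lambda(h')<p$, this follows from \eqref{bad}. If $\#\lambda(h')=p+g'$ with $g'\ge0$, then $\lambda(h')$ contains at least $g'$ elements of $D$. Deleting $g'$ of them destroys at least $g'$ nonzero entries of $\lambda(h')\nu(0)$, and at least $\varphi$ remain. Every nonzero entry of $\lambda(h')\nu(0)$ is counted in $z(h')$, so \eqref{ptw} holds.

Integrating \eqref{ptw} and using \eqref{dens}, we get $\int_0^hz\ge(\varphi-1+\sigma)h$. This also holds at the supremum of the bad points, and beyond that $z\ge\varphi$. So the cost is at least $\varphi-1+\sigma$. The same argument with $x=0$, $y=h$ gives $\varphi-1+\tau$. By Step 2,
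\[C\ge\varphi-1+\gamma-\eta=\Phi(s,\mu)-\eta.\]
This contradicts the choice of $\eta$.
\end{proof}

\section{A mutual information estimate for \texorpdfstring{$k$}{k}-geodesics}\label{sec5}

This section is devoted to the following discretized estimate.

\begin{theorem}\label{info}
Let $\Omega$ be a uniform set of pairs $L=(A,Y)$, $V=(B,X)$ with $Y=X+AB+O(\de)$. Let $0\le r_0<1$, $R=1-r_0$ and $s,\mu>0$. Suppose that for $0\le r\le R$,
\begin{equation}\label{frost}
\bH([A]_r\mid V)\ge sr,\qquad\bH([B]_{r_0+r}\mid L,[B]_{r_0})\ge\mu r.
\end{equation}
Then $\bI(L;V\mid[V]_{r_0})\ge R\,\Phi(s,\mu)$.
\end{theorem}

Fix a small $\e>0$. Choose $\eta>0$ so that Lemma \ref{planar} holds with $3\eta$ in place of $\eta$ for all $u,v\in\e\Z\cap(0,1]$. We will choose a large power of two $M$, independent of $\de$, and put $\omega=R/M$.

\subsection{The sets of scales}

Order the entries of $A$ row by row, with $k$ increasing in each row. Order the entries of $B$ column by column, with $k$ \emph{decreasing} in each column. Let $0\le\alpha<M$ be an integer. Define $\wh A^{\alpha,i,k}$ by applying $[\,\cdot\,]_{(\alpha+1)\omega}$ to the entries of $A$ that precede $(i,k)$, and $[\,\cdot\,]_{\alpha\omega}$ to all other entries. Define $\wh B^{\alpha,k,j}$ in the same way, with exponents $r_0+(\alpha+1)\omega$ and $r_0+\alpha\omega$.

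\begin{lemma}\label{reg}
If $M$ is large enough, there are $u_{ik}(\alpha),v_{kj}(\alpha)\in\e\Z\cap[0,1]$ such that for all indices and all $\theta\in[0,1]$,
\begin{equation}\label{adm}
\begin{split}
\uH\big([A_{ik}]_{(\alpha+\theta)\omega}\mid V,\wh A^{\alpha,i,k}\big)&\ge(u_{ik}(\alpha)\theta-\eta)\omega,\\
\uH\big([B_{kj}]_{r_0+(\alpha+\theta)\omega}\mid L,\wh B^{\alpha,k,j}\big)&\ge(v_{kj}(\alpha)\theta-\eta)\omega.
\end{split}
\end{equation}
Moreover, put $u_{ik}(M)=0$ and, omitting degenerate intervals,
\[S_{ik}=\frac1M\bigcup_{\alpha}\big[\alpha,\alpha+\min\{u_{ik}(\alpha),u_{ik}(\alpha+1)\}\big],\quad T_{kj}=\frac1M\bigcup_\alpha\big[\alpha,\alpha+v_{kj}(\alpha)\big].\]
Then $\cS(x)\ge sx-2ab\e$ and $\cT(x)\ge\mu x-2bc\e$ for all $x\in[0,1]$.
\end{lemma}

\begin{proof}
We treat $A$; the argument for $B$ is the same. List its entries in order as $A_1,\dots,A_{ab}$. For $0\le e\le ab$ and $0\le x\le x'\le1$, let
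\[f_e(x,x')=R^{-1}\,\bH\big([A_1]_{Rx'},\dots,[A_e]_{Rx'}\mid V,[A]_{Rx}\big).\]
These functions are continuous, $f_0=0$, and $0\le f_e-f_{e-1}\le x'-x$. The chain rule, and the fact that conditioning reduces entropy, give
\[f_e(x,x'')\ge f_e(x,x')+f_e(x',x'')\qquad(x\le x'\le x''),\]
with equality when $e=ab$.

Let $g_e^M$ be the step function equal to $Mf_e(\frac\alpha M,\frac{\alpha+1}M)$ on $J_\alpha=[\frac\alpha M,\frac{\alpha+1}M)$. As $M$ runs through the powers of two, $g_e^M$ is a bounded supermartingale. So it converges in $L^1$ to some $g_e$. We have $f_e(x,x')\ge\int_x^{x'}g_e$, with equality when $e=ab$. This holds first for dyadic endpoints, and then for all endpoints by continuity. Put $\rho_e=g_e-g_{e-1}$ and $\rho_e^M=g_e^M-g_{e-1}^M$. These take values in $[0,1]$, and \eqref{frost} gives $\sum_e\int_0^x\rho_e\ge sx$.

Write $J_\alpha=[x,x'')$ and $x'=x+\theta/M$. If $A_e=A_{ik}$, then the first entropy in \eqref{adm}, divided by $R$, is at least
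\[f_e(x,x')+f_{e-1}(x',x'')-f_{e-1}(x,x'')\ge\frac\theta M\rho_e^M(x)-\int_{J_\alpha}\sum_{e'}|g_{e'}-g_{e'}^M|.\]
Call $\alpha$ good if the last integral is at most $\eta/M$. For good $\alpha$, let $u_{ik}(\alpha)$ be $\rho^M_e(x)$ rounded down to a multiple of $\e$. Otherwise let $u_{ik}(\alpha)=0$. Then \eqref{adm} holds.

As $M\to\infty$, the proportion of good $\alpha$ tends to $1$, and both $\rho_e^M$ and $\rho_e^M(\cdot+1/M)$ tend to $\rho_e$ in $L^1$. So $|S_{ik}\cap[0,x]|\ge\int_0^x\rho_e-2\e$ for all $x$, once $M$ is large.
\end{proof}

Fix such an $M$. For integers $0\le h<M$, define
\[w_{ij}(h)=\max\{u_{ik}(\alpha)\oplus v_{kj}(\alpha'):\ 1\le k\le b,\ \alpha+\alpha'=h\}.\]

\begin{lemma}\label{sumw}
We have $\frac1M\sum_{h,i,j}w_{ij}(h)\ge(1-O(\sqrt\e))\,\Phi(s-\sqrt\e,\mu-\sqrt\e)$, where the implicit constant depends only on $n$.
\end{lemma}

\begin{proof}
We first check that $MZ_{ij}\cap(h,h+1)\subset[h,h+w_{ij}(h)]$. Only intervals with indices $\alpha+\alpha'\in\{h-1,h\}$ contribute. For $\alpha+\alpha'=h$ the inclusion is clear. For $\alpha+\alpha'=h-1$, both $u_{ik}(\alpha+1)$ and $v_{kj}(\alpha')$ are positive, and the sum of the two intervals extends past $h$ by at most $u_{ik}(\alpha+1)+v_{kj}(\alpha')-1\le w_{ij}(h)$. Hence $\frac1M\sum w_{ij}(h)\ge\cost(\cS,\cT)$.

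Let $x_1$ minimize $\cS(x)-(s-\sqrt\e)x$ on $[0,1]$, and let $x_2$ minimize $\cT(x)-(\mu-\sqrt\e)x$. The minima are at most $0$, so Lemma \ref{reg} gives $x_1,x_2=O(\sqrt\e)$. Restrict $S_{ik}-x_1$ and $T_{kj}-x_2$ to $[0,1-x_1-x_2]$ and rescale to $[0,1]$. These sets satisfy the hypothesis of Theorem \ref{mann} with parameters $s-\sqrt\e$ and $\mu-\sqrt\e$. So $\cost(\cS,\cT)\ge(1-x_1-x_2)\Phi(s-\sqrt\e,\mu-\sqrt\e)$.
\end{proof}

\subsection{Resampling}

A \emph{coupling} is a probability measure on the product of the set of values of $L$ and the set of values of $V$. It is \emph{admissible} if it satisfies \eqref{adm}, with the numbers $u_{ik}(\alpha),v_{kj}(\alpha)$ fixed above. It has \emph{precision} $z=(z_{ij})$ if $(Y-X-AB)_{ij}=O(\de^{z_{ij}})$ on its support for all $i,j$.

\begin{lemma}\label{resample}
Fix $h,i,j$. Let $z$ have entries $r_0+(h+1)\omega$ at the positions up to and including $(i,j)$ in lexicographic order, and $r_0+h\omega$ elsewhere. Let $z'$ be obtained by lowering $z_{ij}$ to $r_0+h\omega$. If $\pi$ is an admissible coupling with precision $z$, then there is an admissible coupling $\pi'$ with precision $z'$ such that $(L,[V]_{r_0})$ has the same law under $\pi$ and $\pi'$, and
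\[I_\pi(L;V)-I_{\pi'}(L;V)\ge\big(w_{ij}(h)-3\e-o(1)\big)\,\omega\log(1/\de).\]
\end{lemma}

\begin{proof}
Choose $k,\alpha,\alpha'$ attaining $w_{ij}(h)$. Write $\wh A=\wh A^{\alpha,i,k}$ and $\wh B=\wh B^{\alpha',k,j}$. Put
\[Y^*=Y-A\wh B,\qquad X^*=X+\wh A(B-\wh B),\qquad W=(A-\wh A)(B-\wh B).\]
Then
\begin{equation}\label{ident}
Y-X-AB=Y^*-X^*-W.
\end{equation}
Every entry of $W$ is $O(\de^{r_0+h\omega})$. If $i'<i$ or $j'<j$, then $W_{i'j'}=O(\de^{r_0+(h+1)\omega})$. So $W=O(\de^{z'})$ entrywise, for all pairs $(L,V)$. Since the index $k$ is ordered in opposite ways in $A$ and $B$, we also have
\begin{equation}\label{oneterm}
W_{ij}=(A-\wh A)_{ik}(B-\wh B)_{kj}+O(\de^{r_0+(h+1)\omega}).
\end{equation}
Define the following function of $(L,V)$, where $[\,\cdot\,]_{z'}$ is taken entrywise:
\[Q=\big(\wh A,\ \wh B,\ [Y^*]_{z'},\ [X^*]_{z'},\ [V]_{r_0}\big).\]
Once $\wh A$ and $\wh B$ are fixed, $Y^*$ depends only on $L$ and $X^*$ depends only on $V$. So every level set of $Q$ is a product set. Under $\pi$, \eqref{ident} gives $Y^*-X^*=O(\de^{z'})$, and also $X=Y^*+O(\de^{r_0})$. Therefore, under $\pi$,
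\begin{equation}\label{common}
Q\preceq(V,\wh A),\qquad Q\preceq(L,\wh B).
\end{equation}

Define $\pi'$ as follows. Sample $Q$ according to $\pi$, and then sample $L$ and $V$ independently from their conditional laws given $Q$. The resulting pair lies in the sampled level set of $Q$, because this is a product set. So the laws of $(L,Q)$ and $(V,Q)$ are unchanged. In particular the law of $(L,[V]_{r_0})$ is unchanged. We still have $Y^*-X^*=O(\de^{z'})$, so $\pi'$ has precision $z'$ by \eqref{ident}. Writing $H(L,V)=H(Q)+H(L,V\mid Q)$ for both couplings, we get
\begin{equation}\label{drop}
I_\pi(L;V)-I_{\pi'}(L;V)=I_\pi(L;V\mid Q).
\end{equation}

Next we check that $\pi'$ is admissible. Consider an instance of the first line of \eqref{adm}, with indices $(\alpha_1,i_1,k_1)$. Write its left side as $\uH(\xi\mid V,\zeta)$, where $\zeta=\wh A^{\alpha_1,i_1,k_1}$. If $(\alpha_1,i_1,k_1)$ precedes $(\alpha,i,k)$ lexicographically, then $\xi$ and $\zeta$ are functions of $\wh A$, so the law of $(\xi,\zeta,V)$ is unchanged. Otherwise $\wh A$ is a function of $\zeta$, and
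\[\uH_{\pi'}(\xi\mid V,\zeta)\ge\uH_{\pi'}(\xi\mid V,\zeta,Q)=\uH_\pi(\xi\mid\zeta,Q)\ge\uH_\pi(\xi\mid V,\zeta).\]
The equality holds because $\xi,\zeta$ are functions of $L$, which is independent of $V$ given $Q$ under $\pi'$. The inequalities follow from Lemma \ref{mono} and \eqref{common}. The second line of \eqref{adm} is treated in the same way, using the order on the entries of $B$.

It remains to estimate the right side of \eqref{drop}. We may assume that $u=u_{ik}(\alpha)$ and $v=v_{kj}(\alpha')$ are positive. Let $\Delta\sim\de^\omega$ be dyadic, let $x_0=[X^*_{ij}]_{r_0+h\omega}$, and put
\begin{align*}
A'&=\kappa\de^{-\alpha\omega}(A-\wh A)_{ik},& Y'&=\tfrac12+\kappa^2\de^{-r_0-h\omega}(Y^*_{ij}-x_0),\\
B'&=\kappa\de^{-r_0-\alpha'\omega}(B-\wh B)_{kj},& X'&=\tfrac12+\kappa^2\de^{-r_0-h\omega}(X^*_{ij}-x_0).
\end{align*}
Take the constant $\kappa>0$ small. Under $\pi$, these four numbers lie in $[0,1)$, and $|Y'-X'-A'B'|\le\Delta$ by \eqref{ident} and \eqref{oneterm}. Round them down to $\Delta\Z$, and set $L'=(A',Y')$, $V'=(B',X')$. Given $Q$, these are functions of $L$ and $V$ respectively. So $I_\pi(L;V\mid Q)\ge I_\pi(L';V'\mid Q)$.

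Let $A'_\theta$ be the dyadic rounding of $A'$ at scale $\Delta^\theta$. We have $(V',Q)\preceq(V,\wh A)$ and $[A_{ik}]_{(\alpha+\theta)\omega}\preceq(A'_\theta,\wh A)$. Lemma \ref{mono} and \eqref{adm} give $\uH_\pi(A'_\theta\mid V',Q)\ge(u\theta-\eta)\omega$. Apply this for $\theta\in\eta\Z\cap[0,1]$ and use monotonicity in $\theta$. With probability $1-o(1)$,
\[\bp(A'_\theta\mid V',Q)\le\Delta^{u\theta-3\eta}\quad\text{for all }\theta\in[0,1].\]
The corresponding bound for $B'$ given $(L',Q)$ holds for the same reason. So for a set of values of $Q$ of probability $1-o(1)$, the conditional law of $(L',V')$ satisfies the hypotheses of Lemma \ref{planar} at scale $\Delta$. We conclude that $I_\pi(L';V'\mid Q)\ge(u\oplus v-3\e-o(1))\log(1/\Delta)$.
\end{proof}

\subsection{Proof of Theorem \ref{info}}

The normalized counting measure on $\Omega$ is admissible, and it has precision $1=r_0+M\omega$ in every entry. Apply Lemma \ref{resample} successively, with $(h,i,j)$ running in decreasing lexicographic order. There are $acM$ steps, a number independent of $\de$. For the last coupling, $I(L;V)\ge I(L;[V]_{r_0})$, and the right side has kept its original value. Summing over the steps and using Lemma \ref{sumw}, we obtain
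\begin{align*}
\bI(L;V\mid[V]_{r_0})&=\bI(L;V)-\bI(L;[V]_{r_0})\ge\frac RM\sum_{h,i,j}(w_{ij}(h)-3\e)\\
&\ge R\,\Phi(s-\sqrt\e,\mu-\sqrt\e)-O(\sqrt\e).
\end{align*}
Let $\e\to0$ and use Lemma \ref{lsc}. \qed

\section{Proof of Theorem \ref{main}}\label{sec6}

By Section \ref{sec2}, only the lower bound remains. Let $E$ be an $(s,t;m)$-Furstenberg set with associated family $\cV$. Fix $0<s'<s$, $0<t'<t$ and $\gamma>\dim E$. Since $F$ is lower semicontinuous, it suffices to prove $\gamma\ge F(s',t')$.

We first localize. Every pair $L\subset V$ lies in the charts of Section \ref{sec2} after some permutation of the coordinates of $\R^{n+1}$. We apply countable stability of Hausdorff dimension, first inside each $A(l,V)$ and then to $\cV$. After passing to subsets, we may assume that $E$ and $\cV$ are bounded sets in one such pair of charts, that $\cH_\infty^{t'}(\cV)>0$, and that
\[\cH^{s'}_\infty\big(\{A:(A,X+AB)\in E\}\big)\gtrsim1\quad\text{uniformly for }(B,X)\in\cV.\]
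Here $\cH_\infty$ denotes Hausdorff content.

Cover $E$ by arbitrarily small dyadic cubes such that the sum of the $\gamma$-th powers of their side lengths is at most $1$. Let $E_N$ be the union of the cubes of side $2^{-N}$ in the cover. Using countable subadditivity of content twice, we find $N$ and $\cV'\subset\cV$ with $\cH^{t'}_\infty(\cV')\gtrsim N^{-2}$ such that
\[\cH^{s'}_\infty\big(\{A:(A,X+AB)\in E_N\}\big)\gtrsim N^{-2}\quad\text{for }(B,X)\in\cV'.\]
Put $\de=2^{-N}$. By taking finer and finer covers, we get a sequence $\de\to0$.

We use the discrete Frostman lemma \cite[Proposition A.1]{FO}, whose proof works in every dimension. It says that any bounded set $G$ contains $\gtrsim\cH^u_\infty(G)\de^{-u}$ points, lying in distinct dyadic $\de$-cubes, with $O((\rho/\de)^u)$ of them in each ball of radius $\rho\ge\de$. Apply it to $\cV'$, and then to the above set of $A$ for each selected $(B,X)$. Round the resulting quadruples $(A,X+AB,B,X)$ down to the $\de$-grid. This gives $\de^{-s'-t'+o(1)}$ pairs $(L,V)$. By Lemma \ref{unif}, we pass to a uniform subset $\Omega$ with $\bH(L,V)=s'+t'$. Counting values gives
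\begin{equation}\label{KT}
\bH(L)\le\gamma,\quad\bH(V\mid[V]_r)\le t'(1-r),\quad\bH(L\mid V,[A]_r)\le s'(1-r).
\end{equation}
Taking $r=0$, we see that $\bH(V)=t'$ and $\bH(L\mid V)=s'$. The last inequality in \eqref{KT} then gives
\[\bH([A]_r\mid V)\ge s'r\qquad(0\le r\le1).\]

By \eqref{inc}, we have $[V]_r\preceq(L,[B]_r)$ for every $r$. Let $\mu_0=\bH(V\mid L)=\bH(B\mid L)\in[0,bc]$. Then
\begin{equation}\label{last}
\gamma-s'\ge\bI(L;V)=t'-\mu_0.
\end{equation}
We claim that $t'-\mu_0\ge\Phi(s',\mu_0)$. This is clear if $\mu_0=0$. Otherwise take $0<\mu<\mu_0$, and let $r_0$ minimize the continuous function $\bH([B]_r\mid L)-\mu r$ on $[0,1]$. This function is zero at $0$ and positive at $1$, so $r_0<1$. By minimality, \eqref{frost} holds with parameters $s'$ and $\mu$. By \eqref{KT} and Theorem \ref{info},
\begin{align*}
t'(1-r_0)\ge\bH(V\mid[V]_{r_0})&=\bI(L;V\mid[V]_{r_0})+\bH(B\mid L,[B]_{r_0})\\
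&\ge(1-r_0)\big(\Phi(s',\mu)+\mu\big).
\end{align*}
Divide by $1-r_0$ and let $\mu\uparrow\mu_0$. The claim follows from Lemma \ref{lsc}. Together with \eqref{last}, it gives
\[\gamma\ge s'+\max\{\Phi(s',\mu_0),\,t'-\mu_0\}\ge F(s',t').\]
This completes the proof. \qed

\appendix
\section{Two computations of \texorpdfstring{$F(s,t)$}{F(s,t)}}

\begin{proof}[Proof of Corollary \ref{cor1}]
Here $p=ab$, so $\lambda$ is the all-ones matrix and the entries of $\lambda\nu$ are the column sums of $\nu$. Hence $\varphi(ab,q)=a\lceil q/b\rceil$. For $q\ge1$, we have $\chi(ab,q)=1$ exactly when $b$ divides $q-1$. Thus, for integers $0\le e<c$,
\begin{equation}\label{top}
\Phi(s,be+\tau)=ae+\min\{a,\,a-\theta+\tau\}\qquad(0<\tau\le b).
\end{equation}
Take $e=d-m$, so that $t=(a+b)e+\beta$, and consider $\max\{\Phi(s,\mu),t-\mu\}-ae$.

For $\mu\le be$ this is at least $\beta$, with equality at $\mu=be$. For $\mu\ge b(e+1)$ it is at least $a$, with equality at $\mu=b(e+1)$. For $\mu=be+\tau$ in between, it is at least $\min\{a,\frac{a+\beta-\theta}2\}$. If $\frac{a+\beta-\theta}2<\min\{a,\beta\}$, this value is attained at $\tau=\frac{\beta-a+\theta}2\in(0,\theta)$. Therefore
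\[F(s,t)=s+ae+\min\Big\{a,\frac{a+\beta-\theta}2,\beta\Big\}.\]
Finally, $s+ae=(l+1)(d-l)-\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Here $b=1$, so $\varphi(p,q)=pq$, and $\chi(p,q)=1$ for $q\ge1$. Thus \eqref{top} holds with $p$ in place of $a$ and $\theta=p-s$. The preceding computation gives the first formula. If $t\ge(p+1)c$, then $t-\mu\ge pc\ge\Phi(s,\mu)$ for all $\mu\in[0,c]$, so the minimum in \eqref{F} is $t-c$.
\end{proof}

\end{document}
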